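\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\HMto}{\widecheck{\mathit{HM}}}
\newcommand{\HSto}{\widecheck{\mathit{HS}}}
\newcommand{\Cto}{\widecheck C}
\newcommand{\Hto}{\widecheck H}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\SWF}{SWF}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Int}{int}
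\DeclareMathOperator{\Fw}{Fw}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Coul}{Coul}

\begin{document}

\title{The equivalence of Pin(2)-equivariant Seiberg-Witten Floer homologies for arbitrary first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify Lin's $\Pin(2)$-monopole Floer homology with the Borel homology of a Seiberg-Witten Floer spectrum, without assuming that the 3-manifold is a rational homology sphere. Lin's group is the Borel homology of the Sasahira-Stoffregen spectrum whenever that spectrum is defined. For every closed spin 3-manifold, its fully twisted version is the Borel homology of the unfolded spectrum of Khandhawit, Lin and Sasahira. The $S^1$-equivariant analogues hold with $\Z/2$ coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed, connected, oriented 3-manifold with a spin$^c$ structure $\fs$. There are two ways to extract Floer homology from the Seiberg-Witten flow of $(Y,\fs)$. Kronheimer and Mrowka \cite{KM} perturb the flow, blow up the reducible locus and count trajectories. This gives a $\Z[U]$-module $\HMto_*(Y,\fs)$ for every $Y$. Manolescu \cite{Man03} takes Conley indices of finite-dimensional approximations to the flow. This gives an $S^1$-spectrum $\SWF(Y,\fs)$ when $b_1(Y)=0$. Lidman and Manolescu \cite{LM} proved that the Borel homology of this spectrum is $\HMto_*(Y,\fs)$.

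If $\fs$ is self-conjugate, the symmetry group grows to $\Pin(2)$. It acts on the spectrum \cite{Man16}, and it gives rise to F.~Lin's group $\HSto_*(Y,\fs)$ \cite{Lin}, a module over $\cR=\F[Q,V]/(Q^3)$, where $\F=\Z/2$. Pandit \cite{Pan} proved that for rational homology spheres
\begin{equation}\label{eq:pandit}
\HSto_*(Y,\fs)\cong\widetilde H^{\Pin(2)}_*(\SWF(Y,\fs);\F)
\end{equation}
as $\cR$-modules. Xiao \cite{Xiao} proved a counterpart in real Seiberg-Witten theory, again for rational homology spheres.

The left side of \eqref{eq:pandit} makes sense for all $Y$, and the right side has two extensions to $b_1(Y)>0$. Sasahira and Stoffregen \cite{SS} construct a finite spectrum $\mathbf{SWF}^u(Y,\fs,\mathfrak P)$ from a \emph{Floer framing} $\mathfrak P$. This is a trivialization of the polarization, given by spectral sections of the Dirac operators over the Picard torus. They conjecture that the spectrum computes monopole Floer homology, and Lin's theory when $\mathfrak P$ is $\Pin(2)$-equivariant \cite[\S1.2]{SS}. Khandhawit, J.~Lin and Sasahira \cite{KLS} construct, for every $Y$, a direct system of spectra $\underline{\SWF}^A$, the \emph{unfolded} spectrum. They predict that it computes monopole Floer homology with fully twisted coefficients \cite[\S1]{KLS}. As far as we know, neither prediction has been proved for general $Y$ with $b_1(Y)>0$.

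The purpose of this paper is to extend \eqref{eq:pandit} to both spectra. We write $\underline{\HSto}$ and $\underline{\HMto}$ for the fully twisted groups, whose coefficient system has fiber $\F[H^1(Y;\Z)]$; see \S\ref{sec:complex}.

\begin{theorem}\label{thm:pin}
Let $Y$ be a closed, connected, oriented 3-manifold and $\fs$ a self-conjugate spin$^c$ structure. There are the following isomorphisms of relatively graded $\cR$-modules.
\begin{enumerate}[(a)]
\item For every $\Pin(2)$-equivariant Floer framing $\mathfrak P$ of $(Y,\fs)$,
\[\HSto_*(Y,\fs)\cong\widetilde H_*^{\Pin(2)}(\mathbf{SWF}^u(Y,\fs,\mathfrak P);\F).\]
\item For every spin structure $\mathbf s$ inducing $\fs$, with no condition on $Y$,
\[\underline{\HSto}_*(Y,\mathbf s)\cong\widetilde H_*^{\Pin(2)}(\underline{\SWF}^A(Y,\mathbf s;\Pin(2));\F).\]
\end{enumerate}
\end{theorem}

When $b_1(Y)=0$, both statements reduce to \eqref{eq:pandit}. The twisting in (b) cannot simply be removed: for $Y=T^3$, no spectrum of the kind appearing in (a) computes the untwisted group (Remark \ref{rmk:torus}). The proof also gives the following.

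\begin{theorem}\label{thm:circle}
Let $c_1(\fs)$ be torsion. There are isomorphisms of relatively graded $\F[U]$-modules
\[\underline{\HMto}_*(Y,\fs)\cong\widetilde H_*^{S^1}(\underline{\SWF}^A(Y,\fs;S^1);\F)\]
and, if the triple cup product on $H^1(Y;\Z)$ vanishes,
\[\HMto_*(Y,\fs;\F)\cong\widetilde H_*^{S^1}(\mathbf{SWF}^u(Y,\fs,\mathfrak P);\F)\]
for every Floer framing $\mathfrak P$.
\end{theorem}

We do not treat integer coefficients, the other two flavors of Floer homology, or compatibility with cobordism maps.

The proofs in \cite{LM,Pan} build a Morse or Morse-Bott complex for the approximate flow and compare it with the Floer complex. We instead map the homology of the Conley index directly to the Floer complex, and we need no transversality for the approximate flow. The steps are:
\begin{enumerate}[(1)]
\item Prove a high-frequency estimate for approximate trajectories that is valid for spectral sections.
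\item Construct index pairs whose exit sets stay away from the stable set of the \emph{true} flow.
\item Define a map $\Phi$ by counting true half-trajectories whose initial value, with its very negative modes discarded, lies on a given chain.
\item Show that $\Phi$ is $\cR$-linear and respects attractor-repeller decompositions.
\item Show that $\Phi$ is an isomorphism for a single stationary orbit.
\end{enumerate}
The result is a comparison theorem for an arbitrary isolated invariant set (Theorem \ref{thm:local}), from which Theorems \ref{thm:pin} and \ref{thm:circle} follow.

Several ideas come from earlier work. Step (1) is close in spirit to the weighted norms of \cite{SS}. Step (2) is a uniform version of a construction of Conley \cite{Con}, in the form used by Manolescu \cite{Man03}. Step (3) follows the pattern of the half-cylinder problems of Abbondandolo and Schwarz \cite{AS} and of Lipyanskiy's semi-infinite cycles \cite{Lip}. Conley indices and local Morse homology in Hilbert spaces are compared, under different hypotheses, in \cite{IRSSV}. The analysis of moduli spaces near stationary points, including gluing, is taken from \cite{KM,Lin}.

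In \S\ref{sec:prelim} we set up the flows and complexes. Steps (1) and (2) occupy \S\ref{sec:conley}, steps (3) and (4) occupy \S\ref{sec:moduli}, and step (5) is \S\ref{sec:stationary}. The theorems are proved in \S\ref{sec:proof}.

\section{Seiberg-Witten preliminaries}\label{sec:prelim}

Throughout, $c_1(\fs)$ is torsion and $G$ is $S^1$ or $\Pin(2)$. In the second case we fix a spin structure inducing $\fs$. All homology has coefficients in $\F$. The ring $\cR_G=H^*(BG)$ is generated by mod 2 Euler classes of representations of $G$.

\subsection{The Coulomb slice}
Fix a metric and a base connection $A_0$ with flat determinant, the spin connection if $G=\Pin(2)$. The Coulomb slice $\Coul=\ker d^*\oplus\Gamma(\mathbb S)$ is acted on by $G$ and by the group $H^1(Y;\Z)$ of based harmonic gauge transformations. We treat two cases together. In each, $W\to B$ is a $G$-vector bundle with a flat connection $\nabla$ and a family $l=(l_b)$ of self-adjoint operators, and $\nabla l$ has order zero.
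\begin{itemize}
\item \emph{Unfolded case:} $W=\Coul$, $B$ is a point, and $l=*d\oplus D_{A_0}$.
\item \emph{Folded case:} $W=\Coul/H^1(Y;\Z)$, $B$ is the Picard torus, the fiber is $\operatorname{im}d^*\oplus\Gamma(\mathbb S)$, and $l_b=*d\oplus D_b$.
\end{itemize}
Write points of $W$ as $x=(b,v)$. Put $\langle\tau\rangle=(1+\tau^2)^{1/2}$, and let $W_r$ be the completion in the norm $\|\langle l\rangle^rv\|_{L^2}$. Fix a large integer $k$ and set $s=k-\frac12$. From now on $W$ and $\|\cdot\|$ mean $W_s$ and its norm. The irreducible locus is $W^*$.

We perturb the Chern-Simons-Dirac functional by a $G$-invariant element of a large Banach space of sums of cylinder functions; see \cite[\S11.6]{KM}, \cite[Ch.~4, \S2]{Lin} and \cite[\S2]{KLS}. Let $\fq$ be the gradient of the perturbation and $\cL$ the perturbed functional. In Coulomb gauge the flow equation is
\begin{equation}\label{eq:true}
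\dot b=-\beta(x),\qquad \nabla_tv=-l_bv-c(x).
\end{equation}
A \emph{trajectory}, or \emph{true trajectory}, is a solution that is continuous in $W$. It is \emph{complete} if defined on $\R$, and a \emph{half-trajectory} if defined on $[0,\infty)$. Modulo $S^1$, trajectories correspond to gauge equivalence classes of $L^2_{k,\mathrm{loc}}$ solutions on cylinders; in the unfolded case one divides only by null-homotopic gauge transformations. We use the following standard facts.
\begin{enumerate}[(P1)]
\item For each $r\in\frac12\Z$ with $r\ge2$, the maps $\beta$ and $c\colon W_r\to W_r$ are smooth, and they and their derivatives are bounded on bounded sets.
\item $\cL$ is continuous on $W_{s-1}$ and strictly decreases along nonconstant trajectories. A trajectory is smooth in the interior of its domain, is determined by its value at one time, and is either always or never irreducible \cite[\S\S10.7--10.8]{KM}.
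\item For $\fq$ in a compact family, the complete trajectories of finite energy are uniformly bounded in $\Coul/H^1(Y;\Z)$ \cite[\S\S10.7, 11.6]{KM}.
\end{enumerate}
For the unperturbed terms, (P1) holds because $L^2_r$ is an algebra. On $\Coul$, a cylinder function depends on finitely many pairings with smooth sections, so (P1) holds for each cylinder function. We enlarge the weights defining the Banach space so that it holds for their sums, as in \cite[\S2]{KLS}.

\subsection{Eigenvalue cutoffs}\label{sec:cutoffs}
Let $W^I$ be the fiberwise span of the eigenvectors of $l$ with eigenvalues in $I$. Write $v^{>\mu}$, $v^{<\mu}$ for spectral components. We fix numbers $\lambda_n^\pm\to\pm\infty$, a constant $\kappa$, and smooth $G$-invariant subbundles $E_n,P_n$ with
\[
W^{(\lambda_n^-+\kappa,\infty)}\subset E_n\subset W^{[\lambda_n^--\kappa,\infty)},\qquad
W^{(-\infty,\lambda_n^+-\kappa)}\subset P_n\subset W^{(-\infty,\lambda_n^++\kappa]}.
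\]
The intervals $[\lambda_n^\pm-\kappa,\lambda_n^\pm+\kappa]$ are the \emph{windows}. Put $V_n=E_n\cap P_n$. Fix a smooth function $m>0$ on $\R$ which equals a power of $|\tau|$ near each end. Let $p_n$ be the projection onto $V_n$ that is orthogonal for $\langle m(l)\cdot,m(l)\cdot\rangle_{L^2}$. The \emph{approximate flow} on $V_n$ is
\begin{equation}\label{eq:approx}
\dot b=-\beta(x),\qquad p_n\nabla_tv=-p_n(l_bv+c(x)).
\end{equation}
We also need the $L^2$-orthogonal projection $\pi_n\colon W\to E_n$. The $\pi_n$ are uniformly bounded, and $\pi_j\pi_n=\pi_j$ for $n\gg j$.

In the unfolded case we take spectral subspaces, and \eqref{eq:approx} is the flow of $l+p_nc$ used in \cite{Man03,KLS}. In the folded case we assume a $G$-equivariant Floer framing. Sasahira and Stoffregen construct spectral sections with windows of bounded width as above \cite[Ch.~2]{SS}. Their approximate flow is \eqref{eq:approx} with $\fq=0$, written as $\nabla_tv=(\nabla_{\dot b}p_n)v-p_n(lv+c)$; the function $m$ allows for their use of a Sobolev inner product. We assume no bound on $\nabla p_n$.

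\subsection{The Floer complex}\label{sec:complex}
Let $W^\sigma$ be the blow-up of $W$ along the reducibles, and let $\cB=W^\sigma/G$. We call $\fq$ \emph{regular} if the following hold.
\begin{itemize}
\item The stationary orbits in $W$ are nondegenerate.
\item The stationary set in $\cB$ is Morse-Bott. It has one point for each irreducible orbit. For each reducible orbit $Gx$ it has the manifolds $S(\mathcal E)/G_x$, where $\mathcal E$ ranges over the eigenspaces of the perturbed Dirac operator at $x$. These are boundary-stable or boundary-unstable according as the eigenvalue is positive or negative. If $G_x=\Pin(2)$, each $\mathcal E$ is a quaternionic line.
\item The moduli spaces of trajectories satisfy the transversality conditions of \cite[Ch.~2]{Lin}.
\end{itemize}
Regular perturbations exist by \cite[Ch.~4, \S2]{Lin} and \cite[\S\S12, 15]{KM}. A perturbation that is regular for $\Pin(2)$ is regular for $S^1$.

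Lin's complex \cite[Ch.~3]{Lin} is $\Cto=C^o\oplus C^s$. It is generated by $\delta$-chains in the interior and boundary-stable stationary manifolds $\fC$, transverse to the evaluation maps of the moduli spaces. The $\delta$-chains in $\fC$ compute $H_*(\fC)$, and a chain of dimension $j$ has degree $j+\gr\fC$. The differential is
\[
\check\partial=\begin{pmatrix}\partial^o_o&\partial^u_o\bar\partial^s_u\\ \partial^o_s&\bar\partial^s_s+\partial^u_s\bar\partial^s_u\end{pmatrix}.
\]
Its entries take fiber products with the compactified moduli spaces $\breve M^+(\fC,\fC')$, and its diagonal entries also include the boundary of a chain. The Euler class of a representation acts by the operator $\check m(\zeta)$, where $\zeta$ is a generic section of the associated bundle over $\cB$. This operator is defined using parametrized trajectories with $\zeta(\gamma(0))=0$; see \cite[\S\S2, 6]{Pan} for this description of the module structure.

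In the folded case the homology of $\Cto$ is $\HMto_*(Y,\fs;\F)$ or $\HSto_*(Y,\fs)$. For $\Pin(2)$, Lin uses $\jmath$-invariant chains in $W^\sigma/S^1$. Pulling chains back from $\cB$ maps our complex to his and commutes with $\check m(\zeta)$. It is a quasi-isomorphism because it is one on each stationary manifold. In the unfolded case, $\cB$ covers the folded $\cB$ with fiber $H^1(Y;\Z)$, and the homology of $\Cto$ is by definition $\underline{\HMto}_*(Y,\fs)$ or $\underline{\HSto}_*(Y,\mathbf s)$. The spin structure $\mathbf s$ determines the lift of $\jmath$ to the cover.

An \emph{isolating neighborhood} is a closed, bounded, $G$-invariant set $A\subset W$ such that the union $S=\Inv A$ of the complete trajectories in $A$ lies in $\Int A$. We call $S$ an \emph{isolated invariant set}. For regular $\fq$ it contains finitely many stationary orbits. The broken trajectories lying over $S$ form a closed subset of $\breve M^+(\fC,\fC')$. This subset is also open, because $S$ is compact (Lemma \ref{lem:conv}) and lies in $\Int A$. Using only these components, and only stationary manifolds over $S$, we obtain a complex $\Cto(S)$ with operators $\check m(\zeta)$. Its homology is $\Hto_*(S)$.

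\section{Conley indices}\label{sec:conley}

\subsection{Compactness}
The next two lemmas use only (P1) and the form of the equations. They apply uniformly to compact families of equations, since a parameter can be treated as a base coordinate of zero velocity.

\begin{lemma}\label{lem:tails}
For each $R$ there are $C,\mu_0$, independent of $n\gg0$, with the following property. If $(b,v)\colon[t_0,t_1]\to W$ is a true or approximate trajectory with $\|v\|\le R$, and $\mu\ge\mu_0$, then
\begin{align*}
\|v(t)^{>2\mu}\|&\le Ce^{-\mu(t-t_0)}\|v(t_0)^{>\mu}\|+C/\mu,\\
\|v(t)^{<-2\mu}\|&\le Ce^{-\mu(t_1-t)}\|v(t_1)^{<-\mu}\|+C/\mu.
\end{align*}
\end{lemma}

\begin{proof}
Choose $\eta\in C_c^\infty(\R)$ with $\eta(\tau)=\tau$ on $[-\kappa,\kappa]$, and put
\[\omega(\tau)=\tau-\eta(\tau-\lambda_n^-)-\eta(\tau-\lambda_n^+).\]
This function is constant on each window. Hence every function of $\omega(l)$ preserves $V_n$ and commutes with $p_n$. It follows that $p_n$ is also orthogonal for
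\[(u,u')=\langle a(l)u,u'\rangle_{L^2},\qquad a=(m/m\circ\omega)^2.\]
The function $a$ equals $1$ away from the windows, and $a^{\pm1}$ and their derivatives are bounded independently of $n$. For the true flow we take $\omega(\tau)=\tau$, $a=1$ and $p_n=1$.

If the Fourier transform of $h'$ is integrable, Duhamel's formula gives
\[
\nabla h(l)=\frac1{2\pi}\int_\R\widehat{h'}(t)\int_0^1e^{i\theta tl}(\nabla l)e^{i(1-\theta)tl}\,d\theta\,dt.
\]
Since $\nabla l$ has order zero and $e^{itl}$ is an isometry of each $W_r$,
\begin{equation}\label{eq:fourier}
\|\nabla h(l)\|_{W_r\to W_r}\le C_r\|\widehat{h'}\|_{L^1}.
\end{equation}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The right side of \eqref{eq:fourier} is bounded, uniformly in $n$ and $\mu$, when $h$ is $a$, $\chi(\omega-3\mu/2)$ or $\langle\omega\rangle^{1/2}$. Indeed, for the first two, $h'$ is supported in at most two intervals of bounded length and has bounded derivatives. The third differs by a function of that kind from $\langle\tau\rangle^{1/2}$, whose derivative is a symbol of negative order. As $2s$ is an integer, the Leibniz rule shows that
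\[T=\chi(\omega(l)-3\mu/2)\,\langle\omega(l)\rangle^s\]
and $\nabla T$ are uniformly bounded from $W$ to $L^2$.

Put $w=Tv$. Since $Tw\in V_n$, equation \eqref{eq:approx} gives
\[(w,T\nabla_tv)=(Tw,p_n\nabla_tv)=-(w,lw)-(w,Tc).\]
No derivative of $p_n$ appears. The terms containing $\nabla T$ and $\nabla a(l)$ are bounded as above, so
\[\tfrac12\tfrac d{dt}(w,w)\le-(w,lw)+C(w,w)^{1/2}.\]
For large $\mu$, the function defining $T$ vanishes on $(-\infty,\mu]$ and is comparable to $\langle\tau\rangle^s$ on $[2\mu,\infty)$. Thus $(w,lw)\ge\mu(w,w)$, and the first estimate follows by integration. For the second, reverse time and the sign of $l$.
\end{proof}

Call a bounded subset of $W$ \emph{upper tight} if $\|v^{>\mu}\|\to0$ uniformly on it as $\mu\to\infty$, and \emph{lower tight} if $\|v^{<-\mu}\|\to0$ uniformly. A set is precompact exactly when it is both.

\begin{lemma}\label{lem:conv}
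Let $\gamma_i$ be uniformly bounded trajectories on closed intervals whose endpoints converge in $[-\infty,\infty]$. Suppose they are all true, or approximate with $n_i\to\infty$. Then a subsequence converges in $W$, locally uniformly on the interior of the limiting interval, to a true trajectory. Moreover:
\begin{enumerate}[(a)]
\item Convergence in $W_{s-1}$ is uniform up to any finite endpoint.
\item Convergence in $W$ is uniform up to a finite left endpoint if the initial values are upper tight, and up to a finite right endpoint if the final values are lower tight. If the intervals shrink to a point, we require both conditions.
\item If the $\gamma_i$ are complete, they are bounded in every $W_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h\in C_c^\infty(\R)$ and large $i$ we have $h(l)p_{n_i}=h(l)$. Hence $h(l)\nabla_tv_i=-h(l)(lv_i+c)$. By \eqref{eq:fourier}, the paths $(b_i,h(l)v_i)$ are equicontinuous, and they lie in a compact set. The remaining modes are uniformly small in $W_{s-1}$ by boundedness, and uniformly small in $W$ on the stated ranges by Lemma \ref{lem:tails}. Now apply Arzel\`a-Ascoli. The limit satisfies \eqref{eq:true} after applying any $h(l)$, so it satisfies \eqref{eq:true}.

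For complete trajectories, Lemma \ref{lem:tails} bounds both tails by $C/\mu$. Summing dyadically gives a bound in $W_{s+1/2}$, and (c) follows by iteration.
\end{proof}

A \emph{limit point} of a sequence of sets $K_n\subset V_n$ is a limit in $W$ of points $x_i\in K_{n_i}$ with $n_i\to\infty$.

Let $A$ isolate $S$, and let $S_n$ be the maximal invariant subset of $A\cap V_n$ for the approximate flow. By Lemma \ref{lem:conv}, $S$ is compact, $\bigcup S_n$ is precompact, and all limit points of $(S_n)$ lie in $S$. Thus $A\cap V_n$ isolates $S_n$ for large $n$. We write $I_n(S)$ for its $G$-equivariant Conley index \cite{Con,Flo,Sal}. For large $n$ the set $S_n$ does not depend on $A$. By (c), it does not depend on the Sobolev norm in which $A$ is taken either. Finally, if $A$ is isolating for a compact family of true flows, then $A\cap V_n$ is isolating for the whole family for large $n$, so $I_n$ is constant along the family.

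\subsection{Admissible pairs}
Let $A^+$ be the set of initial values of half-trajectories in $A$. Let $A^\partial\subset A^+$ correspond to the half-trajectories that meet $\partial A$. By Lemmas \ref{lem:tails} and \ref{lem:conv}, $A^+$ is closed and lower tight. The set $A^\partial$ is also closed. Indeed, the times at which half-trajectories meet $\partial A$ are bounded, since otherwise a limit would be a complete trajectory in $A$ meeting $\partial A$.

\begin{lemma}\label{lem:proper}
Let $X\subset W$ be closed and lower tight. Then $\pi_n|_X$ is proper. If $K_n\subset V_n$ have upper tight union and no limit point in $X$, then $K_n\cap\pi_nX=\varnothing$ for large $n$.
\end{lemma}

\begin{proof}
If $y_i\in X$ and $\pi_ny_i$ converges, then $\{y_i\}$ is also upper tight, hence precompact. Suppose $y_i\in X$ and $\pi_{n_i}y_i\in K_{n_i}$ with $n_i\to\infty$. Then $\{y_i\}$ is again precompact, and $\|y_i-\pi_{n_i}y_i\|\to0$. This produces a limit point in $X$.
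\end{proof}

\begin{definition}
A sequence $\mathbf K=(K_n,K_n')$ of compact $G$-pairs in $V_n$, defined for large $n$, is \emph{admissible} for $A$ if
\begin{itemize}
\item $\bigcup K_n$ is upper tight;
\item $(K_n)$ has no limit point in $A^\partial$;
\item $(K_n')$ has no limit point in $A^+$.
\end{itemize}
It is an \emph{admissible index pair} if, in addition, $(K_n,K_n')$ is an index pair for $S_n$ and $K_n\setminus K_n'\subset A$.
\end{definition}

The union of two admissible sequences is admissible. For $K\subset A\cap V_n$, let $\Fw(K)$ be the set of points reached from $K$ by forward approximate trajectories in $A$.

\begin{lemma}\label{lem:cofinal}
For every admissible $\mathbf K$ there is an admissible index pair $(N_n,L_n)$ in $A$ with $\Fw(N_n)=N_n$, $\Fw(L_n)=L_n$, and
\[K_n\cap A\subset N_n,\qquad (K_n'\cap A)\cup(N_n\cap\partial A)\subset L_n.\]
If $\mathbf K$ is empty, we may assume that every limit point of $(N_n)$ is the endpoint of a trajectory $(-\infty,0]\to A$.
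\end{lemma}

\begin{proof}
Choose compact $G$-invariant neighborhoods $\Omega_n$ of $S_n$ in $A\cap V_n$, so small that their union is precompact and all their limit points lie in $S$. Set
\begin{align*}
K_n^1&=(K_n\cap A)\cup\Omega_n,& N_n&=\Fw(K_n^1),\\
K_n^2&=(K_n'\cap A)\cup(N_n\cap\partial A),& L_n&=\Fw(K_n^2).
\end{align*}
The set $N_n$ is compact. For a limit of endpoints of longer and longer segments has its whole backward orbit in $A$; this orbit enters $\Omega_n$, so the point lies in $N_n$. By Lemma \ref{lem:tails}, $\bigcup N_n$ is upper tight.

Let $y$ be a limit point of $(N_n)$, the limit of endpoints of segments starting at $x_i\in K^1_{n_i}$. We apply Lemma \ref{lem:conv}(b). If the lengths are bounded, the segments subconverge to a trajectory from $\lim x_i$ to $y$. Otherwise $y$ is the endpoint of a trajectory $(-\infty,0]\to A$. This proves the last assertion, since $\lim x_i\in S$ when $\mathbf K$ is empty. It also shows that $y\notin A^\partial$. Otherwise the first case would give $\lim x_i\in A^\partial$, and the second would give a complete trajectory in $A$ meeting $\partial A$.

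Since $A^+\cap\partial A\subset A^\partial$, it follows that $(K_n^2)$ has no limit point in $A^+$. Consider segments in $A$ starting in $K^2_{n_i}$, with $n_i\to\infty$. Suppose that their lengths tend to infinity, or that their lengths are bounded and their endpoints converge to a point of $A^+$. In either case their starting points subconverge to a point of $A^+$, which is impossible. So for large $n$, orbits from $K_n^2$ leave $A$ in bounded time, and $L_n$ is compact and disjoint from $S_n$. Also, $(L_n)$ has no limit point in $A^+$.

Finally, $S_n\subset\Int N_n\setminus L_n$, and an orbit can leave $N_n$ only through $N_n\cap\partial A\subset L_n$. So $(N_n,L_n)$ is an index pair.
\end{proof}

For compact pairs, $H_*^G(K,K')$ denotes \v Cech Borel homology. With coefficients in $\F$ this theory is exact and depends only on $K/K'$. It maps naturally to the singular Borel homology of any open pair containing $(K,K')$. For an index pair it is the reduced Borel homology of the Conley index, which has the homotopy type of a finite $G$-complex.

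\section{Moduli spaces of half-trajectories}\label{sec:moduli}

In this section and the next, $\fq$ is regular and $A$ isolates $S$.

\subsection{The compactified moduli spaces}
Let $M^*(\fC)$ be the moduli space of irreducible half-trajectories converging in $\cB$ to $\fC$. It is empty if $\fC$ is boundary-unstable. We use the following facts from \cite[\S\S17.3, 18.2, 24.4]{KM} and \cite[Ch.~2, \S\S5--6]{Lin}. The space $M^*(\fC)$ is a separable Hilbert manifold. The limit map $\ev_+\colon M^*(\fC)\to\fC$ is a submersion. The initial value map $r\colon M^*(\fC)\to W^*/G$ is smooth, and $r$ and $dr$ are injective by unique continuation. The positive spectral part of $dr$ is Fredholm, and its negative part is compact. Here the splitting may be taken with respect to $l$, because in Coulomb gauge the Hessian differs from $l$ by an operator of order zero.

Write $E_n^*=E_n\cap W^*$. Then $\pi_nr$ is a Fredholm map to $E_n^*/G$ on the open set where it is defined. By additivity of the index under gluing, and since $c_1(\fs)$ is torsion,
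\begin{equation}\label{eq:index}
\operatorname{ind}(\pi_nr)=-\gr\fC-\nu_n
\end{equation}
for a number $\nu_n$ independent of $\fC$. For $n\gg j$ we have $\nu_n-\nu_j=\operatorname{rank}(E_n/E_j)$.

\begin{lemma}\label{lem:broken}
Let $\gamma_i$ be half-trajectories in $A$ with $\gamma_i(0)\to y\in W^*$. After passing to a subsequence, they all lie in one $M^*(\fC)$ and converge to a broken trajectory. Its first piece is the half-trajectory from $y$, and its other pieces lie over $S$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:conv}, the $\gamma_i$ converge uniformly on $[0,1]$ to an irreducible trajectory. So the spinorial energy $\Lambda_\fq$ of \cite{KM} is bounded there. The drop of $\cL$ along $\gamma_i$ is bounded because $A$ is bounded. Consequently the total increase of $\Lambda_\fq$ along $\gamma_i$ is bounded \cite[\S16.3]{KM}. The limit of $\Lambda_\fq$ at a reducible end is the corresponding eigenvalue, which is positive. Thus only finitely many $\fC$ occur, and $\Lambda_\fq$ is bounded along the $\gamma_i$. With these bounds, the compactness theorem for a cylindrical end applies; see \cite[\S24.6]{KM} and \cite[Ch.~2, \S6]{Lin}. The pieces of the limit lie over $A$ because $A$ is closed.
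\end{proof}

Define
\[U_n=E_n\setminus\pi_nA^\partial,\qquad U_n'=E_n\setminus\pi_nA^+.\]
These sets are open by Lemma \ref{lem:proper}. The reducibles have infinite codimension in $E_n$, and $G$ acts freely on $E_n^*$. Hence
\[H_*^G(U_n,U_n')=H_*\big((U_n\cap E_n^*)/G,(U_n'\cap E_n^*)/G\big).\]

Consider the maps given by $\pi_nr$ on the spaces $M^*(\fC)$, and on their fiber products with the strata of the spaces $\breve M^+(\fC,\fC')$. These form a countable family of Fredholm maps. By the Sard-Smale theorem, we may compute the homology above using smooth simplices all of whose faces are transverse to this family. For such a simplex $\sigma\colon\Delta\to(U_n\cap E_n^*)/G$, put
\[
M(\sigma,\fC)=\{(p,\gamma)\in\Delta\times M^*(\fC)\mid \gamma\text{ lies in }A,\ \pi_nr(\gamma)=\sigma(p)\}.
\]
Let $M^+(\sigma,\fC)$ be the corresponding space of broken trajectories.

\begin{prop}\label{prop:glue}
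The space $M^+(\sigma,\fC)$ is empty for all but finitely many $\fC$. With the map $\ev_+$, it is a $\delta$-chain in $\fC$ of dimension $\dim\Delta-\gr\fC-\nu_n$. Its codimension-one faces are:
\begin{enumerate}[(i)]
\item $M^+(\sigma|_F,\fC)$, for $F$ a facet of $\Delta$;
\item $M^+(\sigma,\fC_1)\times_{\fC_1}\breve M^+(\fC_1,\fC)$, for $\fC_1$ interior or boundary-stable;
\item $M^+(\sigma,\fC_1)\times_{\fC_1}\breve M^+(\fC_1,\fC_2)\times_{\fC_2}\breve M^+(\fC_2,\fC)$, for $\fC_1$ boundary-stable and $\fC_2$ boundary-unstable.
\end{enumerate}
All complete trajectories here lie over $S$.
\end{prop}

\begin{proof}
Since $\pi_n|_{A^+}$ is proper, the initial values that occur form a compact subset of $W^*$. Finiteness and compactness then follow from Lemma \ref{lem:broken}. Since $\sigma$ avoids $\pi_nA^\partial$, every broken trajectory in $M^+(\sigma,\fC)$ has compact image in $\Int A$. So lying in $A$ is an open and closed condition, and it can be ignored in the local analysis. The dimension is given by \eqref{eq:index}.

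The map $\pi_n$ is a submersion, so
\[\mathcal P=\{(p,[y])\in\Delta\times W^*/G\mid[\pi_ny]=\sigma(p)\}\]
is a Hilbert manifold with corners. Locally, $M(\sigma,\fC)$ is the fiber product of $\mathcal P$ and $M^*(\fC)$ over $\cB$. The moduli space of a compact 4-manifold $X$ with a cylindrical end attached has the same description, with the Hilbert manifold $M(X)$ of solutions on $X$ in place of $\mathcal P$. Its structure near broken trajectories is given by \cite[Theorem 24.7.2]{KM} and \cite[Ch.~2, Propositions 6.12 and 6.14]{Lin}.

We recall that proof, to check that it applies to $\mathcal P$. Cut a broken trajectory into compact pieces and necks near the stationary manifolds. The local gluing theorem (\cite[Theorem 18.2.1]{KM}, \cite[Ch.~2, \S5]{Lin}) parametrizes the solutions on a neck of length $T\in(T_0,\infty]$ by a fixed ball. The boundary values converge in $C^\infty_{\mathrm{loc}}$ as $T\to\infty$. Nearby solutions are cut out by matching the boundary values of consecutive pieces. At $T=\infty$ the matching equations are transverse, except for one real equation at each boundary-obstructed piece. Omitting those equations and applying the implicit function theorem gives the local thickening, and the omitted equations give the map $\delta$.

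The manifold $M(X)$ enters only through its smooth map to $\cB$ and the transversality of the resulting finite-dimensional fiber products. Our choice of $\sigma$ provides these for $\mathcal P$, and for its faces. Since $\mathcal P$ contains no reducibles, the first piece is always irreducible and unobstructed. The codimension-one faces are therefore (i), together with those for trajectories leaving an interior stationary point. These are (ii) and (iii).
\end{proof}

Define
\[\phi_A(\sigma)=\sum_\fC\,[M^+(\sigma,\fC),\ev_+]\in\Cto(S).\]
Our transversality condition ensures that these chains are allowed in $\Cto(S)$. The faces (ii) and (iii) are the fiber product terms of $\check\partial\phi_A(\sigma)$, so Proposition \ref{prop:glue} gives $\check\partial\phi_A=\phi_A\partial$. Also, $\phi_A$ vanishes on simplices in $U_n'$. We obtain
\[\phi_A\colon H^G_{*+\nu_n}(U_n,U_n')\to\Hto_*(S).\]

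\subsection{The $Q$- and $V$-actions}
\begin{prop}\label{prop:module}
The map $\phi_A$ takes the cap product with the Euler class of any representation of $G$ to the corresponding operator $\check m(\zeta)$.
\end{prop}

\begin{proof}
The definition of $\phi_A$ makes sense for any transverse map from a compact manifold with corners. If a cycle is built from such maps, a generic smooth triangulation does not change the homology class of its image. To see this, apply $\phi_A$ to the prism on the cycle and subdivide one end. Thus, for a relative cycle $z$ and a generic section $\zeta$, the image of the cap product with $[z]$ is represented by $\phi_A(z\cap\zeta^{-1}(0))$.

We use two homotopies. The first cuts down $M^+(\sigma,\fC)\times[0,1]$ by the condition
\[\zeta\big(\pi_n\gamma(0)+\tau(1-\pi_n)\gamma(0)\big)=0,\qquad\tau\in[0,1].\]
The argument of $\zeta$ is always irreducible. At $\tau=0$ the condition is $\zeta(\sigma(p))=0$, and at $\tau=1$ it is $\zeta(\gamma(0))=0$.

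The second uses triples $(p,\gamma,t)$ with $t\in[0,\infty)$ and $\zeta(\gamma(t))=0$. We compactify by allowing the marked point to lie on any piece of a broken trajectory. This is the moduli space used to prove the composition law (\cite[\S26.1]{KM}, \cite[Ch.~3, \S3]{Lin}), with $\mathcal P$ in place of the first cobordism and a marked cylinder as the second. Compactness follows from Lemma \ref{lem:broken}, and the local structure is obtained as in Proposition \ref{prop:glue}. Let $\Psi(\sigma)$ be the resulting chain.

The face $t=0$ is the face $\tau=1$ of the first homotopy. The faces over $\partial\Delta$ give $\Psi(\partial\sigma)$. The faces (ii) and (iii) with the marked point on the first piece give the fiber product terms of $\check\partial\Psi(\sigma)$. Those with the marked point on a later piece give $\check m(\zeta)\phi_A(\sigma)$. Summing over $z$ shows that $\phi_A(z\cap\zeta^{-1}(0))$ is homologous to $\check m(\zeta)\phi_A(z)$.
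\end{proof}

\subsection{The comparison map}
If $\mathbf K$ is admissible, then $(K_n,K_n')\subset(U_n,U_n')$ for large $n$ by Lemma \ref{lem:proper}. So $\phi_A$ induces a map $\phi_{\mathbf K}\colon H^G_{*+\nu_n}(K_n,K_n')\to\Hto_*(S)$. In the statements below, how large $n$ must be may depend on the sequences and neighborhoods involved.

\begin{prop}\label{prop:Phi}
For large $n$ there is an $\cR_G$-linear map
\[\Phi_n\colon\widetilde H^G_{*+\nu_n}(I_n(S))\to\Hto_*(S)\]
with the following properties.
\begin{enumerate}[(a)]
\item $\Phi_n=\phi_{\mathbf K}$ for every admissible index pair $\mathbf K$.
\item For every admissible $\mathbf K$ there is a based $G$-map $f\colon K_n/K_n'\to I_n(S)$ with $\phi_{\mathbf K}=\Phi_nf_*$.
\item $\Phi_n$ does not depend on $A$, and is additive under disjoint unions of isolated invariant sets.
\end{enumerate}
\end{prop}

\begin{proof}
Given $\mathbf K$, choose $\mathbf N=(N_n,L_n)$ as in Lemma \ref{lem:cofinal}. Let $f\colon K_n/K_n'\to N_n/L_n$ be the identity on $K_n\cap A$ and send the rest to the base point. Both pairs include into the admissible pair
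\[\big(K_n\cup N_n,\ K_n'\cup L_n\cup\overline{K_n\setminus A}\big),\]
whose quotient is $N_n/L_n$. Hence $\phi_{\mathbf K}=\phi_{\mathbf N}f_*$.

If $\mathbf K$ is an admissible index pair, then $f$ is induced by the inclusion of index pairs $(K_n\cap A,K_n'\cap A)\subset(N_n,L_n)$. Composing this inclusion with the flow for a long time gives the canonical equivalence of \cite[\S4]{Sal}, so $f$ is homotopic to that equivalence. Given two admissible index pairs, apply Lemma \ref{lem:cofinal} to their union. It follows that they define the same map $\Phi_n$. This proves (a) and (b), and linearity is Proposition \ref{prop:module}.

For (c) it suffices to compare isolating neighborhoods $A'\subset A$ of $S$. Let $X\subset A^+$ correspond to the half-trajectories that are not contained in $\Int A'$. Like $A^\partial$, this set is closed. It contains $A^\partial$ and $(A')^\partial$ and is disjoint from $S$. Apply Lemma \ref{lem:cofinal} to $A'$ and the empty sequence, obtaining $(N_n,L_n)$. A limit point of $(N_n)$ in $A^+$ lies on a complete trajectory in $A$, and so lies in $S\subset(A')^+$. Hence $(N_n)$ has no limit point in $X$, and $(L_n)$ has none in $A^+$. Thus $(N_n,L_n)$ is admissible for $A$ as well, and for large $n$ it lies in
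\[(E_n\setminus\pi_nX,\ E_n\setminus\pi_nA^+).\]
On this pair $\phi_A$ and $\phi_{A'}$ count the same half-trajectories.

Finally, let $A=A_1\sqcup A_2$. An admissible index pair contained in $A_1$ misses $\pi_nA_2^+$ for large $n$, and vice versa. This gives additivity.
\end{proof}

\subsection{Attractors and repellers}
A \emph{Lyapunov function} on $A$ is a continuous $G$-invariant function $g\colon W_{s-1}\to\R$ which strictly decreases along nonconstant trajectories in $A$. For example, $\cL$ is one. Suppose $g\ne\theta$ at all stationary points in $A$, and let
\[S'=\Inv(A\cap\{g\le\theta\}),\qquad S''=\Inv(A\cap\{g\ge\theta\}).\]
Then $\Cto(S')$ is a subcomplex of $\Cto(S)$ with quotient $\Cto(S'')$.

\begin{prop}\label{prop:triple}
For large $n$, $(S_n',S_n'')$ is an attractor-repeller pair in $S_n$. The maps $\Phi_n$ take the long exact sequence of $I_n(S')\to I_n(S)\to I_n(S'')$ to that of $\Cto(S')\to\Cto(S)\to\Cto(S'')$.
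\end{prop}

\begin{proof}
Assume $\theta=0$. Choose $\epsilon>0$ so that $|g|>3\epsilon$ at all stationary points in $A$. Half-trajectories in $A$, forward or backward, converge to stationary orbits. Therefore
\[A'=A\cap\{g\le2\epsilon\},\qquad A''=A\cap\{g\ge-\epsilon\}\]
isolate $S'\subset\{g<-3\epsilon\}$ and $S''\subset\{g>3\epsilon\}$. Also, every half-trajectory in $A''$ stays in $\{g>3\epsilon\}$.

For large $n$, no approximate trajectory in $A$ runs from $\{g\le0\}$ to $\{g\ge\epsilon\}$. Otherwise we obtain segments in $\{0\le g\le\epsilon\}$ running from one level to the other. If their lengths are unbounded, a limit is a complete trajectory in this band, and there is none. If their lengths are bounded, Lemma \ref{lem:conv}(a) gives a true trajectory along which $g$ increases by $\epsilon$, which is also impossible.

Take $(N_n,L_n)$ for $A$ from Lemma \ref{lem:cofinal}, and put
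\[M_n=L_n\cup\Fw(N_n\cap\{g\le0\}).\]
The second set in this union lies in $\{g<\epsilon\}$. It is compact by the argument used for $N_n$, because a backward orbit in $A'$ approaches $S_n'\subset\Int N_n\cap\{g<0\}$. We have $\Fw(M_n)=M_n$, $M_n\setminus L_n\subset A'$ and $N_n\setminus M_n\subset A''$. Moreover, $S_n'\subset\Int M_n\setminus L_n$ and $S_n''\subset\Int N_n\setminus M_n$. So $(M_n,L_n)$ and $(N_n,M_n)$ are index pairs for $S_n'$ and $S_n''$, and $(N_n,M_n,L_n)$ is an attractor-repeller index triple.

A limit point of $(M_n)$ in $A^+$ has $g\le\epsilon$, and it does not lie in $A^\partial$. Its half-trajectory therefore lies in $\Int A'$, and the point is not in $(A'')^+$. Since also $(A')^+\subset A^+$ and $(A'')^\partial\subset A^\partial$, these two index pairs are admissible for $A'$ and $A''$ respectively.

By Lemma \ref{lem:proper}, the triple lies in the open triple $(U_n,O_n,U_n')$, where
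\[O_n=U_n\setminus\pi_n(A^+\cap\{g\ge2\epsilon\}).\]
The half-trajectories in $A$ starting over $O_n$ lie in $\Int A'$. So $\phi_A=\phi_{A'}$ on chains in $O_n$. The half-trajectories in $A$ that end in $S''$ are exactly those in $A''$. So the component of $\phi_A$ in $\Cto(S'')$ is $\phi_{A''}$. Thus $\phi_A$ maps the short exact sequence of chain complexes of the open triple to the short exact sequence of Floer complexes.
\end{proof}

\section{Stationary points}\label{sec:stationary}

In this section $S=Gx$ is a single stationary orbit. By Proposition \ref{prop:Phi}(c), we may take $A$ to be a small neighborhood of $S$.

Suppose $G=\Pin(2)$ and $x$ is not a fixed point. Then $S$ is the disjoint union of $S^1x$ and $\jmath S^1x$. Choose $A=A_1\sqcup\jmath A_1$ accordingly. The Conley index is induced from the $S^1$-equivariant index of $S^1x$. The Floer complex and the map $\Phi_n$ are identified with those of $S^1x$ for the group $S^1$. So it is enough to treat two cases:
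\begin{enumerate}[(I)]
\item $x$ is fixed by $G$;
\item $G=S^1$ and $x$ is irreducible.
\end{enumerate}

\subsection{The local Conley index}
\begin{lemma}\label{lem:sphere}
For large $n$, the module $\widetilde H_*^G(I_n(S))$ is isomorphic to $H_*(BG_x)$ with a shift of grading.
\end{lemma}

\begin{proof}
We first make the bundles constant. Identify a small ball around the image of $x$ in $B$ with a ball centered at $0$ in a vector space, and trivialize $W$ over it by the flat connection. For $\tau\in[0,1]$, use the operator $l_{\tau b}$ and the cutoffs $V_n(\tau b)$, $p_n(\tau b)$ over the point $b$. Absorb the order zero operator $l_b-l_{\tau b}$ into $c$. The true flow does not depend on $\tau$, and Lemma \ref{lem:conv} applies to this family. By continuation we may set $\tau=0$. We then regard $b$ as a fiber coordinate on which $l$ vanishes. Now $W$ is a vector space, and the approximate vector field is $p_n(l+c)$.

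In case (II) we next pass to a slice. Choose a spinor eigenvector $e$ of $l$ with $\langle x,e\rangle_{L^2}$ real and positive. Let $W'$ be the real $L^2$-orthogonal complement of $ie$. Near $x$ it is a slice for $S^1$, and the quotient vector field on it is $l+c'$, where
\[c'(y)=c(y)-\frac{\operatorname{Re}\langle c(y),ie\rangle}{\operatorname{Re}\langle iy,ie\rangle}\,iy.\]
Here $i$ acts on the spinor component. For large $n$, the projection $p_n$ fixes $ie$ and preserves $W'$. So the quotient of the approximate vector field is $p_n(l+c')$. The index $I_n(S)$ is the smash product of $S^1_+$ with the index of $x$ in the slice. In this case we replace $(W,c)$ by $(W',c')$ for the rest of the proof.

It remains to show that the index of the point $x$ is a representation sphere of $G_x$; the lemma then follows from the Thom isomorphism. The operator $H=l+Dc_x$ is conjugate to the Hessian of $\cL$ on the local gauge slice. That Hessian is self-adjoint and invertible. Hence $\dot z=-Hz$ has no nonzero bounded complete solution.

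Consider the family
\[c_\epsilon(z)=\epsilon^{-1}(c(x+\epsilon z)-c(x)),\qquad c_0=Dc_x.\]
The unit ball is isolating for $l+c_0$. By Lemma \ref{lem:conv}, it is isolating for $l+c_\epsilon$ for all $\epsilon\le\epsilon_0$. After rescaling, this says that the ball of radius $\epsilon_0$ about $x$ is isolating throughout the homotopy
\[y\mapsto ly+c(x)+\tau^{-1}\big(c(x+\tau(y-x))-c(x)\big),\qquad\tau\in[0,1],\]
from $H(y-x)$ to $l+c$. Next, a large ball about $0$ is isolating throughout the homotopy $H(y-\tau x)$. So for large $n$ our index is that of the linear vector field $p_nH$ on $V_n$, with a ball as isolating neighborhood. A linear vector field for which a ball is isolating has no purely imaginary eigenvalue. Its index is the sphere of its unstable subspace.
\end{proof}

\subsection{The bottom class}
Let $\fC_0$ be the stationary point $[x]$ in case (II). In case (I), let it be the stationary manifold of the smallest positive eigenvalue. Put $d=\gr\fC_0$.

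In case (I), filter $\Cto(S)$ by the eigenvalue. The boundary-stable manifolds are the $S(\mathcal E)/G$, and the grading of each exceeds $d$ by the total real dimension of the preceding positive eigenspaces. These manifolds are complex projective spaces for $G=S^1$, and copies of $\R P^2$ in gradings $d,d+4,\dots$ for $G=\Pin(2)$. Thus in both cases (I) and (II),
\begin{equation}\label{eq:bound}
\dim\Hto_{d+j}(S)\le\dim H_j(BG_x)\quad\text{for all }j\in\Z.
\end{equation}
A point of $\fC_0$ represents a nonzero class, because all other boundary-stable manifolds have grading at least $d+2$.

\begin{lemma}\label{lem:bottom}
For large $n$ there is a class in the image of $\widetilde H_*(I_n(S))\to\widetilde H^G_*(I_n(S))$ which $\Phi_n$ sends to the class of a point of $\fC_0$.
\end{lemma}

\begin{proof}
Choose $\gamma\in M^*(\fC_0)$ lying in $\Int A$, and put $y=\gamma(0)$. In case (II) take the constant trajectory. In case (I), the space $M^*(\fC_0)$ is nonempty since $\fC_0$ is boundary-stable, and we translate any element of it far enough in time.

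We claim that if $\gamma_i$ are half-trajectories in $A$ with $\gamma_i(0)\to y$, then $\gamma_i\to\gamma$ in $M^*(\fC_0)$. By Lemma \ref{lem:broken}, any subsequence has a further subsequence converging to a broken trajectory with first piece $\gamma$. Any other pieces lie over $x$ and strictly decrease the eigenvalue, so they would end on a boundary-unstable manifold. This is impossible because the $\gamma_i$ are irreducible. The claim follows.

Along a subsequence with $E_j$ nested, the kernels of $d(\pi_jr)$ at $\gamma$ are finite-dimensional and decreasing. Their intersection is zero since $dr$ is injective. So for some $j_0$, the map $\pi_{j_0}r$ embeds a neighborhood $\mathcal O$ of $\gamma$. The same is then true of $\pi_jr$ for all $j\gg j_0$.

Points $y_j\in A^+$ with $\pi_jy_j=\pi_jy$ converge to $y$ as $j\to\infty$, because $A^+$ is lower tight. By the claim, we can therefore fix $j$ so that $\gamma$ is the only half-trajectory in $A$ over $[\pi_jy]$. By properness, all half-trajectories in $A$ over a small neighborhood of $[\pi_jy]$ lie in $\mathcal O$. Take a small disk through $[\pi_jy]$ normal to the submanifold $\pi_jr(\mathcal O)$, and lift it to $E_j^*$. This gives a map
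\[\sigma\colon(D,\partial D)\to(U_j,U_j')\]
whose moduli space is the single point $\gamma$. So $\phi_A[\sigma]$ is the class of a point of $\fC_0$.

Let $h\in C_c^\infty(\R)$ equal $1$ near $0$, and replace $\sigma$ by $h(l/\mu)\sigma$ for large $\mu$. This is a uniformly small change inside $E_j^*$, so it preserves the class of $\sigma$. Now the image of $\sigma$ lies in a bounded spectral range.

For $n\gg j$, let $D_n\to V_n$ be the disk of points $\sigma(p)+w$. Here $p\in D$, and $w$ lies in the orthogonal complement of $E_j$ in $E_n$, with $\|w\|\le\rho$. Choose $\rho$ larger than $\|\pi_ny'-\pi_jy'\|$ and $\|y'-\pi_jy'\|$ for all $y'\in A$ and all $n$. The moduli spaces of $D_n$ for $\pi_n$ are then those of $\sigma$ for $\pi_j$. So $\phi_A[D_n]$ is again the class of a point.

The $G$-orbits of the images of $(D_n,\partial D_n)$ form an admissible sequence. Indeed, their union is upper tight. A limit point projects under $\pi_j$ into $G\sigma(D)\subset U_j$, so it is not in $A^\partial$. A limit point $y'$ of the boundaries either projects into $U_j'$ or has $\|y'-\pi_jy'\|=\rho$, so it is not in $A^+$. By Proposition \ref{prop:Phi}(b), the image of the fundamental class of $D_n/\partial D_n$ in $I_n(S)$ is the required class.
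\end{proof}

\begin{prop}\label{prop:orbit}
If $S$ is a stationary orbit, then $\Phi_n$ is an isomorphism for large $n$.
\end{prop}

\begin{proof}
The class $\alpha$ of Lemma \ref{lem:bottom} is nonzero. It comes from nonequivariant homology, so it is annihilated by all elements of $\cR_G$ of nonzero degree. By Lemma \ref{lem:sphere}, the domain of $\Phi_n$ is a shift of $H_*(BG_x)$, which is $\F$ in case (II) and the graded dual of $\cR_G$ in case (I). In this module the bottom class is the only nonzero element with that annihilation property, and every nonzero submodule contains it.

So $\alpha$ is the bottom class, and it has degree $d+\nu_n$. The kernel of $\Phi_n$ is a submodule not containing $\alpha$, so it is zero. By \eqref{eq:bound}, $\Phi_n$ is also surjective.
\end{proof}

\section{Proofs of Theorems \ref{thm:pin} and \ref{thm:circle}}\label{sec:proof}

\begin{theorem}\label{thm:local}
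Let $\fq$ be regular and let $S$ be any isolated invariant set, in the folded or the unfolded case. For large $n$,
\[\Phi_n\colon\widetilde H^G_{*+\nu_n}(I_n(S))\to\Hto_*(S)\]
is an isomorphism of $\cR_G$-modules.
\end{theorem}

\begin{proof}
We induct on the number of values that $\cL$ takes at the stationary points of $S$. If there is at most one, then $S$ is a finite union of stationary orbits, and Propositions \ref{prop:Phi}(c) and \ref{prop:orbit} apply. Otherwise choose $\theta$ strictly between two consecutive values. Apply Proposition \ref{prop:triple} with $g=\cL$, followed by the five lemma.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:pin} and \ref{thm:circle}, folded case]
Use the spectral sections of \cite{SS}, and choose a regular $\fq$. By (P3), a sufficiently large ball bundle $A$ is isolating for the perturbations $t\fq$, for all $t\in[0,1]$. At $t=1$, the set $S=\Inv A$ contains all complete trajectories of finite energy. So $\Cto(S)$ is the entire Floer complex.

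For large $n$, continuation identifies $I_n(S)$ with the index of the unperturbed approximate flow. As noted after Lemma \ref{lem:conv}, this index is the same for the isolating neighborhoods used in \cite{SS}. By construction, $\mathbf{SWF}^u(Y,\fs,\mathfrak P)$ is a formal desuspension of this index by a virtual representation of $G$. The Thom isomorphism and Theorem \ref{thm:local} give Theorem \ref{thm:pin}(a) and the second statement of Theorem \ref{thm:circle}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:pin} and \ref{thm:circle}, unfolded case]
A regular perturbation has discrete critical set modulo gauge, so it may be used to define the unfolded spectrum. We recall the definition from \cite[\S5]{KLS}. Let $\mathrm{Str}$ be the union of the $H^1(Y;\Z)$-translates of a large Sobolev ball. It contains all complete trajectories of finite energy in its interior. One chooses functions $g_1,\dots,g_{b_1(Y)}$, each the sum of $\cL$ and a slowly growing proper function of one harmonic coordinate. They strictly decrease along nonconstant trajectories in $\mathrm{Str}$. Put $g=\max_jg_j$, or $g=\cL$ if $b_1(Y)=0$. For a sequence $\theta_i\to\infty$ avoiding the values of the $g_j$ at stationary points, the sets
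\[J_i=\mathrm{Str}\cap\{g\le\theta_i\}\]
are bounded isolating neighborhoods. Put $S^i=\Inv J_i$. The $i$th term of $\underline{\SWF}^A$ is $I_n(S^i)$ for $n\gg0$, desuspended by the negative part of $V_n$ and by a fixed normalization. The maps of the system are the attractor maps. Writing $H_i$ for the Borel homology of the $i$th term, the Borel homology of $\underline{\SWF}^A$ is $\varinjlim H_i$.

Take $s$ larger than the Sobolev index used to define $\mathrm{Str}$. A small neighborhood of $S^{i+1}$ in $W$ then lies in $J_{i+1}$, and $g$ is a Lyapunov function on it. The attractor associated with the level $\theta_i$ is $S^i$. Fix $i_0$ and take $n$ large. Theorem \ref{thm:local} and Proposition \ref{prop:triple} give $\cR_G$-linear isomorphisms
\[H_i\to\Hto_*(S^i),\qquad i\le i_0,\]
commuting with the maps of the two direct systems. Their degree does not depend on $n$, since $\nu_n$ grows by the rank added to $E_n$.

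These groups are finite in each degree. So the isomorphisms $H_i\to\Hto_*(S^i)$ of the given degree form a compact set in the product topology. The compatibility conditions are closed, and we have shown that any finite number of them can be satisfied. Hence there is a compatible family of isomorphisms for all $i$. The full Floer complex is the increasing union of the subcomplexes $\Cto(S^i)$. Passing to the direct limit gives Theorem \ref{thm:pin}(b) and the first statement of Theorem \ref{thm:circle}.
\end{proof}

\begin{remark}
When $b_1(Y)=0$ the isomorphisms preserve the absolute gradings. Indeed, \S\ref{sec:stationary} shows that $\nu_n$ is the finite-dimensional Morse index of the reducible minus $\gr\fC_0$. By the index computation of \cite[Proposition 9.9]{LM} (see also \cite[\S6.1]{Pan}), this is the shift $\dim W^{(\lambda_n^-,0)}+2n(Y,\fs,g)$ in the definition of $\SWF(Y,\fs)$.
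\end{remark}

\begin{remark}\label{rmk:torus}
The spectra in Theorem \ref{thm:pin}(a) are finite, their $S^1$-actions are semifree, and their $S^1$-fixed sets are Thom spectra over the Picard torus. For the torsion spin$^c$ structure on $T^3$, no such spectrum $X$ has $\widetilde H_*^{\Pin(2)}(X)\cong\HSto_*(T^3,\fs)$ as relatively graded $\cR$-modules. On both sides the Gysin sequence recovers the dimensions of the $S^1$-equivariant groups from the action of $Q$ \cite[Ch.~4, \S3]{Lin}. By localization, $\widetilde H_j^{S^1}(X)$ has dimension $4$ for large $j$. But $\HMto_j(T^3,\fs;\F)$ has dimension $3$ for large $j$ \cite[\S35.3]{KM}. This reflects the polarization obstruction observed by Kronheimer and Manolescu \cite{KMa}.
\end{remark}

\end{document}
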